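\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Far}{\mathcal{F}}
\newcommand{\Max}{\mathcal{M}}
\newcommand{\Lag}{\mathscr{L}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Out}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Nul}{\mathcal{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\jq}{\langle q\rangle}
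\newcommand{\ex}{\mathrm{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stability of Minkowski spacetime without decay]{The Global Stability of Minkowski Spacetime for the Einstein-Nonlinear Electromagnetic System with Non-Decaying Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Minkowski spacetime is globally stable for the Einstein equations coupled to any covariant Lagrangian electrodynamics that reduces to Maxwell's theory for weak fields, with no assumption that the initial metric tends to the Euclidean one. It is enough that the metric perturbation be $O(\ep)$ and that the second fundamental form and the electromagnetic field be $O(\ep/r)$, with the corresponding bounds for finitely many derivatives. The solution is global in wave coordinates, stays $O(\ep)$-close to the Minkowski metric, and is causally geodesically complete. The statement fails if the bound is relaxed by any factor tending to infinity. The result is new already in vacuum, where stability was known when the sizes of the data on dyadic annuli are square summable. The proof uses an orthonormal frame built from two solutions of the Weyl equation, in which the field equations satisfy the classical null condition, and coordinates built from the Gauss map of a single light cone.
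\end{abstract}

\maketitle

\section{Introduction}

This article concerns the $1+3$-dimensional Einstein-nonlinear electromagnetic system
\begin{equation}\label{E:System}
R_{\mu\nu}-\tfrac12 g_{\mu\nu}R=\mathbf{T}_{\mu\nu},\qquad d\Far=0,\qquad d\Max=0 .
\end{equation}
The unknowns are a Lorentzian metric $g$ and a two-form $\Far$. The matter model is given by a Lagrangian $\Lag(I_1,I_2)$, where $I_1=\frac12\Far_{\mu\nu}\Far^{\mu\nu}$ and $I_2=\frac14\Far_{\mu\nu}{}^\star\Far^{\mu\nu}$. With $\Lag_i=\partial\Lag/\partial I_i$,
\begin{equation}\label{E:Constitutive}
{}^\star\Max=2\Lag_1\Far+\Lag_2{}^\star\Far,\qquad
\mathbf{T}_{\mu\nu}=-2\Lag_1\Far_{\mu\kappa}\Far_\nu{}^{\kappa}+(\Lag-I_2\Lag_2)g_{\mu\nu}.
\end{equation}
We assume only that $\Lag$ is smooth near the origin and that
\begin{equation}\label{E:Lagrangian}
\Lag=-\tfrac12 I_1+O(I_1^2+I_2^2).
\end{equation}
This covers the Maxwell and Born-Infeld models, and the vacuum equations are the case $\Far=0$. No energy or causality condition is imposed.

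Speck \cite{Sp} proved that Minkowski spacetime is a stable solution of \eqref{E:System} when the initial metric is $(1+2M/r)\delta_{jk}+o(r^{-1-\kappa})$ and the other data are $o(r^{-2-\kappa})$, for some $\kappa>0$. We remove these decay hypotheses.

\medskip
\noindent\textbf{Assumptions on the initial data.}
The data are smooth fields $(\bar g,K,\mathfrak D,\mathfrak B)$ on $\R^3$ that satisfy the constraint equations of \eqref{E:System}. They are the first and second fundamental forms, the electric displacement and the magnetic induction. For $\lambda\ge1$ let $\mathcal A_\lambda=\{\lambda\le 1+|x|\le2\lambda\}$. The \emph{size of the data at scale $\lambda$} is
\begin{equation}\label{E:DataNorm}
\sN(\lambda)=\sum_{|I|\le9}\lambda^{|I|-\frac32}\|\partial^I(\bar g_{jk}-\delta_{jk})\|_{L^2(\mathcal A_\lambda)}
+\sum_{|I|\le8}\lambda^{|I|-\frac12}\|\partial^I(K,\mathfrak D,\mathfrak B)\|_{L^2(\mathcal A_\lambda)} .
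\end{equation}
In particular $\sN\lesssim\ep$ if, to the orders appearing in \eqref{E:DataNorm},
\[
|\partial^I(\bar g_{jk}-\delta_{jk})|\le\ep(1+|x|)^{-|I|},\qquad
|\partial^I(K,\mathfrak D,\mathfrak B)|\le\ep(1+|x|)^{-1-|I|}.
\]

\begin{quote}
\textbf{Main Results.} If $\ep=\sup_\lambda\sN(\lambda)$ is sufficiently small, then \eqref{E:System} has a smooth solution in wave coordinates on all of $\R^{1+3}$. It is causally geodesically complete, $g$ differs from the Minkowski metric $m$ by $O(\ep)$, and $\Far$ and the curvature tend to zero at infinity. If $\sN(\lambda)\to0$, however slowly, then $g\to m$ at infinity. The hypothesis cannot be weakened to $\sN(\lambda)\le\ep w(\lambda)$ for any function $w\to\infty$.
\end{quote}

The precise statements are Theorem \ref{T:Main} and Proposition \ref{P:Sharp} in Section \ref{S:Global}.

\subsection{Comparison with previous work}

The vacuum stability theorem is due to Christodoulou and Klainerman \cite{CK}. Lindblad and Rodnianski \cite{LR} proved it in wave coordinates. These two proofs were extended to the Einstein-Maxwell system by Zipser \cite{BZ} and Loizelet \cite{Lo} respectively, and the second was extended to \eqref{E:System} in \cite{Sp}. The smallness condition of \cite{Sp} involves at least as many derivatives as \eqref{E:DataNorm}, and it implies $\sN(\lambda)\lesssim\ep\lambda^{-1}$.

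In vacuum the required decay has been lowered in several steps. Up to the number of derivatives, Bieri \cite{BZ} needs slightly more than $\sN\lesssim\ep\lambda^{-1/2}$. Shen \cite{Sh1} needs $\sN\lesssim\ep\lambda^{-\delta}$ for some $\delta>0$, as do Luk, Oh and Warnick \cite{LOW}, who use a different method. The closest result is Shen's recent theorem \cite{Sh3}, which proves stability for maximal vacuum data for which $\sum_j\sN(2^j)^2$ is small. For a spherically symmetric counterpart see Shen and Wan \cite{SW}.

When only $\sup\sN$ is small, Shen \cite{Sh2} proved vacuum stability in the exterior of an outgoing cone. Stability of the interior is stated as an open problem in \cite{Sh3}. Chen and Klainerman \cite{ChK} constructed data of this kind, with the longer-term aim of finding a counterexample. Theorem \ref{T:Main} shows that stability does hold. It also allows non-maximal data and electromagnetic fields, and it shows that wave coordinates remain global. Proposition \ref{P:Examples} gives data that it covers and that are not asymptotically flat.

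We do not improve the known results in regularity: \cite{Sh3} needs three derivatives of $\bar g$ where we use nine. We work with smooth data and Lagrangians, although no bound is assumed beyond \eqref{E:DataNorm}. For rapidly decaying data, \cite{Sp} contains finer asymptotics than ours.

\subsection{Discussion of the analysis}

\subsubsection{Growing energies}
Each dyadic time interval produces errors of the same scale-invariant size, and these cannot be summed. We therefore estimate the unweighted $L^2$ energy of the connection in $\{|x|\le3t\}$, whose natural size is $\ep^2t$. The errors from $t\approx T$ are then $O(\ep^3T)$, and they form a geometric series.

\subsubsection{The frame}
In wave coordinates the equations satisfy only the weak null condition of \cite{LR}, and the offending term cannot be absorbed in this energy. We work instead in a frame built from two solutions of the Weyl equation. The connection and the electromagnetic field then solve a symmetric hyperbolic system that satisfies the null condition \cite{Kl}. The use of spinor equations to select a frame goes back to Witten \cite{Wi}. Related frame gauges, and hyperbolic systems for the connection, appear in Nester \cite{Ne} and Estabrook, Robinson and Wahlquist \cite{ERW}.

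\subsubsection{The coordinates}
The light cones of $g$ are displaced by $O(\ep t)$, so the Minkowski vectorfields of the wave coordinates cannot be used. We straighten one cone. Its points are labelled by the direction of the null generator in our frame, that is, by a Gauss map. With this choice the transport equations for the geometry of the cone are damped. The top derivative is recovered from the Raychaudhuri and Codazzi equations, as in \cite{CK}. The wave coordinates are estimated last, as solutions of a linear equation.

\subsubsection{The norms}
We use Klainerman's vectorfields \cite{Kl}, Alinhac's ghost weight \cite{Al}, and a dyadic decomposition like that of \cite{MTT}. In the energy argument the radiating components are only square integrable across the cone. This idea comes from the work of Luk and Rodnianski \cite{LuR} on impulsive waves, and similar mixed norms are used in \cite{Sh3}.

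\subsection{Outline of the article}
Section \ref{S:Notation} fixes notation. Sections \ref{S:Frame} and \ref{S:Algebra} derive the frame equations and their null structure. Section \ref{S:IVP} treats the region controlled by local theory and defines the coordinates. Section \ref{S:Norms} introduces the norms. Sections \ref{S:Energy}--\ref{S:Pointwise} contain the a priori estimates. Section \ref{S:Global} states and proves the main results.

\section{Notation}\label{S:Notation}

We fix $\delta\in[0,\frac12)$. An \emph{envelope} is a nonincreasing function $\ep:[1,\infty)\to(0,\ep_0]$ such that $\lambda^\delta\ep(\lambda)$ is nondecreasing. Until Section \ref{SS:Sharp} we assume that $\sN\le\ep$ for some envelope and that $\ep_0$ is sufficiently small. Constants $C$, and those implied by $\lesssim$, $\approx$ and $O$, depend only on $\Lag$ and $\delta$.

Wave coordinates are $y=(y^0,\vec y)$, and $\tau=1+|y|$. The data are placed on $\Sigma=\{y^0=1\}$. The coordinates adapted to the cone are $(t,x)=(x^0,x)$, with
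\[
r=|x|,\qquad \omega=x/r,\qquad q=r-t,\qquad \jq=(1+q^2)^{1/2}.
\]

The Levi-Civita connection of $g$ is $\D$. For an orthonormal frame $e_a$ $(a=0,\dots,3)$ with dual coframe $\theta^a$, we set
\[
\Gamma(X)X'=X^aX'^b\D_{e_a}e_b,\qquad C(X,X')=\Gamma(X)X'-\Gamma(X')X .
\]
Thus $[e_a,e_b]=C(e_a,e_b)=C_{ab}{}^ce_c$ and $d\theta^c(e_a,e_b)=-C_{ab}{}^c$. The indices $j,k$ run from $1$ to $3$. Given $\omega\in S^2$, let
\[
\ell^a=(1,\omega),\qquad \ell_a=(-1,\omega),\qquad \ell=\ell^ae_a,\qquad \tilde e_j=e_j-\omega_j\omega^ke_k .
\]

We use the two-spinor calculus of \cite{PR}, applied to the metric $-g$. The letter $c$ denotes numerical constants whose values play no role. In frame components, the operator $W_A\mapsto e^A{}_{B'}(W_A)$ is a constant invertible matrix times $\sigma^ae_a$. Here $\sigma^0=1$, and the $\sigma^j$ are Hermitian $2\times2$ matrices with $\sigma^j\sigma^k+\sigma^k\sigma^j=2\delta^{jk}$. These matrices act on the first index of any array $W_{A\cdots}$. Arrays carry the standard real inner product $\langle\cdot,\cdot\rangle$. The orthogonal projections $\Pi=\frac12(1+\omega_j\sigma^j)$ and $\Pi^\perp=1-\Pi$ satisfy
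\begin{equation}\label{E:Pi}
\ell_a\sigma^a=-2\Pi^\perp,\qquad \Pi\sigma^a\Pi=\ell^a\Pi .
\end{equation}
Finally, $O(W^n)$ denotes a smooth function of $W$, and possibly of $\omega$, that vanishes to order $n$ at $W=0$.

\section{The Einstein-Nonlinear Electromagnetic System in a Spinor Frame}\label{S:Frame}

Let $(g,\Far)$ solve \eqref{E:System}, with $\Far$ small. Let $\kappa_0,\kappa_1$ solve the Weyl equation
\begin{equation}\label{E:Weyl}
\D_{AA'}\kappa^A=0,
\end{equation}
and suppose that $\kappa_{0A}\kappa_1^A=\ex^{2\rho}$ for a complex function $\rho$. Then $o_C=\ex^{-\rho}\kappa_C$ $(C=0,1)$ is a normalized dyad, and it determines an orthonormal frame $e_a$. All components below refer to this dyad and frame.

Let $(E,B)$ be the electric and magnetic parts of $\Far$ in this frame. The corresponding parts of $\Max$ are $D=\partial\Lag/\partial E$ and $H=-\partial\Lag/\partial B$. By \eqref{E:Lagrangian} we may use $(E,H)$ as unknowns, and $(D,B)=(E,H)+O((E,H)^3)$. Define $U=(\psi,\gamma,\phi)$ as follows:
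\begin{itemize}
\item $\psi_{ABCA'}$ are the components of $\ex^{-\rho}\D_{AA'}(\kappa_C)_B$;
\item $\gamma_{AA'}=e_{AA'}(\bar\rho)$;
\item $\phi_{AB}$ is the symmetric spinor of the two-form with electric part $E$ and magnetic part $H$.
\end{itemize}
Equation \eqref{E:Weyl} says that $\psi$ is symmetric in $A,B$. Moreover,
\begin{equation}\label{E:psiGamma}
\psi_{ABCA'}=\Gamma_{AA'BC}\pm\bar\gamma_{AA'}\epsilon_{BC},
\end{equation}
where the spin coefficients $\Gamma_{AA'BC}$ are symmetric in $B,C$. Hence $\Gamma$, $C_{ab}{}^c$ and $e_a\rho$ are constant-coefficient real-linear functions of $U$.

The array $U$ is deliberately redundant. It takes values in the real vector space $\mathcal V$ defined by the symmetries of $\psi$ and $\phi$ and by the relation $\psi_{A[BC]A'}=\pm\bar\gamma_{AA'}\epsilon_{BC}$.

\begin{proposition}\label{P:System}\textbf{(The frame equations)}
We have
\begin{equation}\label{E:U}
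\Pp_gU:=\big(\sigma^a+\mathcal B^a(U)\big)e_aU=Q(U,U)+O(U^3).
\end{equation}
The $\mathcal B^a(U)=O(U^2)$ are symmetric real-linear maps, and $Q$ is a symmetric bilinear map. Before multiplication by the constant matrix of Section \ref{S:Notation}, $Q(U,U)$ is a sum of contractions of products of two of $\psi,\gamma,\phi$ and their conjugates.

If $\Box_gy^\mu=0$ and $Y^\mu_a=e_a(y^\mu)-\delta^\mu_a$, with $a$ regarded as the index pair $AA'$, then
\begin{equation}\label{E:Y}
\sigma^ae_aY=Q'(U,\mathrm{Id}+Y)
\end{equation}
for a constant bilinear map $Q'$.
\end{proposition}

\begin{proof}
Let $\Phi_{ABA'B'}$ be the trace-free Ricci spinor. For a solution of \eqref{E:Weyl}, the spinor Ricci identities \cite[\S4.9]{PR} give $\Box\kappa_B=cR\kappa_B$. Splitting into parts symmetric and antisymmetric in $A',B'$, they also give
\begin{equation}\label{E:Ricci}
\D^A{}_{B'}\D_{AA'}\kappa_B=c\,\Phi_{BDA'B'}\kappa^D+cR\,\epsilon_{A'B'}\kappa_B .
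\end{equation}
The Weyl curvature does not appear. By \eqref{E:System}--\eqref{E:Lagrangian}, $\Phi_{ABA'B'}=c\,\phi_{AB}\bar\phi_{A'B'}+O(U^4)$ and $R=O(U^4)$. Writing \eqref{E:Ricci} in components yields the equation for $\psi$.

Every scalar $f$ satisfies
\begin{equation}\label{E:Scalar}
\D^A{}_{B'}\D_{AA'}f=c\,\epsilon_{A'B'}\Box f .
\end{equation}
Applying $\Box$ to $\ex^{2\rho}=\kappa_{0A}\kappa_1^A$ shows that $\Box\rho$ is a sum of quadratic contractions plus $cR$. So \eqref{E:Scalar} with $f=\bar\rho$ yields the equation for $\gamma$. With $f=y^\mu$ and $f_{AA'}=e_{AA'}f$ it yields \eqref{E:Y}, in the form
\begin{equation}\label{E:Yspinor}
e^A{}_{B'}(f_{AA'})=\pm\Gamma^A{}_{B'A}{}^Df_{DA'}\pm\bar\Gamma^A{}_{B'A'}{}^{D'}f_{AD'} .
\end{equation}

Form $\curl$ and $\dv$ with the $e_j$. The equations $d\Far=d\Max=0$ express
\[
e_0D-\curl H,\qquad e_0B+\curl E,\qquad \dv D,\qquad \dv B
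\]
as bilinear functions of $\Gamma$ and $(\Far,\Max)$. If $(D,B)$ is replaced by $(E,H)$, they become $\D^A{}_{B'}\phi_{AB}=0$. The six evolution equations correspond to the symmetric part of $\sigma^ae_a\phi$, and the two divergence equations to its antisymmetric part.

Restoring $(D,B)$ adds terms $O(U^3)$ and $O(U^2)e_a\phi$. In the evolution equations the latter have a symmetric coefficient matrix, because $D\cdot dE+B\cdot dH=d(\Lag+B\cdot H)$. In the divergence equations the coefficient maps symmetric spinors to antisymmetric ones. We add its transpose, which acts on the antisymmetric part of $e_a\phi$. That part vanishes, so the equations are unchanged, and $\mathcal B^a$ is now symmetric.
\end{proof}

\section{The Algebraic Structure of the Nonlinearities}\label{S:Algebra}

\begin{definition}
For $\omega\in S^2$ let $\Nul_\omega=\{U\in\mathcal V:\Pi^\perp U=0\}$. A linear function of $U\in\mathcal V$ with coefficients smooth in $\omega$ is \emph{good} if it vanishes on $\Nul_\omega$.
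\end{definition}

By rotation invariance, $\Pi^\perp|_{\mathcal V}$ has constant rank. Hence a good quantity is a linear function of $\Pi^\perp U$ with coefficients smooth in $\omega$. Likewise, a bilinear form that vanishes on $\Nul_\omega\times\Nul_\omega$ is a sum of products that each contain a good factor.

\begin{lemma}\label{L:Null}\textbf{(The null condition)}
Let $U\in\Nul_\omega$. Then $\Pi Q(U,U)=0$ and $\Pi Q'(U,\cdot)=0$. Furthermore,
\begin{equation}\label{E:BadGamma}
\Gamma(X)X'=g(X,\ell)\Lambda X'+g(hX,X')\ell-g(X',\ell)hX,
\end{equation}
where $\Lambda$ is $g$-antisymmetric with $\Lambda\ell\in\R\ell$, and $h$ is $g$-symmetric with $he_0=h\ell=0$.
\end{lemma}

\begin{proof}
Choose a spin basis $\xi,\hat\xi$ whose null directions are those of $e_0\pm\omega^je_j$. By \eqref{E:Pi}, $\Pi^\perp$ corresponds to the symbol $\xi^A\bar\xi_{B'}$. Thus $\Pi^\perp W=0$ exactly when $W$ has the factor $\xi_A$. A right-hand side is annihilated by $\Pi$ exactly when it has the factor $\bar\xi_{B'}$.

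By symmetry, $U\in\Nul_\omega$ therefore has $\phi_{AB}\propto\xi_A\xi_B$ and $\psi_{ABCA'}=\xi_A\xi_Bp_{CA'}$. By \eqref{E:psiGamma}, $\bar\gamma_{AA'}$ is a nonzero multiple of $\xi_A\xi^Cp_{CA'}$. It also has the factor $\bar\xi_{A'}$, because $\gamma$ has the factor $\xi_A$. Hence $\xi^C\bar\xi^{A'}p_{CA'}=0$, and
\begin{equation}\label{E:BadU}
\psi_{ABCA'}=\xi_A\xi_B\big(p_C\bar\xi_{A'}+p'\xi_C\bar{\hat\xi}_{A'}\big),\qquad \gamma_{AA'}\propto\xi_A\bar\xi_{A'}
\end{equation}
for some spinor $p_C$ and number $p'$.

Give $\xi,\bar\xi$ the weight $+1$ and $\hat\xi,\bar{\hat\xi}$ the weight $-1$. Contraction preserves the total weight. Every term of $U$ has weight at least $2$, so every term of $Q(U,U)$ has weight at least $4$. The right-hand sides for $\gamma$ and $\phi$ have two indices, so they vanish. The one for $\psi$ has four, so it is a multiple of $\xi_B\xi_C\bar\xi_{A'}\bar\xi_{B'}$. Thus $\Pi Q(U,U)=0$.

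From \eqref{E:BadU},
\[
\Gamma_{AA'BC}=\xi_A\bar\xi_{A'}\,\xi_{(B}p_{C)}+p'\,\xi_A\bar{\hat\xi}_{A'}\,\xi_B\xi_C .
\]
Since $\xi^A\xi_A=0$, both terms on the right of \eqref{E:Yspinor} have the factor $\bar\xi_{B'}$. Thus $\Pi Q'(U,\cdot)=0$.

The infinitesimal Lorentz transformation $\xi_{(B}p_{C)}$ has $\xi$ as an eigenspinor, which gives the term containing $\Lambda$ in \eqref{E:BadGamma}. The complex vector $\mathsf m=\xi\bar{\hat\xi}$ is orthogonal to $e_0$ and $\ell$, and $\xi_B\xi_C\epsilon_{B'C'}$ is a multiple of $\ell\wedge\mathsf m$. So the second term gives the rest of \eqref{E:BadGamma}, with $h$ the real part of a multiple of $\mathsf m\otimes\mathsf m$.
\end{proof}

\begin{corollary}\label{C:Good}\textbf{(Good components of the connection)}
The following quantities are good:
\begin{enumerate}
\item $\Gamma(\ell)X$ and $g(C(X,X'),\ell)$, for all $X,X'$;
\item $\Gamma(X)\ell$ and $C(X,X')$, for $X,X'$ orthogonal to $\ell$;
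\item $C(\ell,X)-\theta^0(C(\ell,X))\,\ell$, for all $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use \eqref{E:BadGamma} and its consequence $C(X,X')=g(X,\ell)(\Lambda+h)X'-g(X',\ell)(\Lambda+h)X$. Note that $g((\Lambda+h)X,\ell)=-g(X,\Lambda\ell)$ is a fixed multiple of $g(X,\ell)$.
\end{proof}

The electromagnetic characteristics may lie outside the light cone of $g$, so the energy flux through that cone need not be positive. To take traces on the cone we carry one additional frame derivative. Put $U_b=e_bU\in\mathcal V$ and $\bU=(U,U_0,\dots,U_3)$.

\begin{proposition}\label{P:Extended}\textbf{(Structure of the differentiated system)}
We have $\Pp_g\bU=\mathcal Q+O(\bU^3)$, where $\mathcal Q$ is quadratic in $\bU$. Modulo $O(\bU^3)$, $\Pi\mathcal Q$ is bilinear in $\bU$ and $\Pi^\perp\bU$, with coefficients smooth in $\omega$.
\end{proposition}

\begin{proof}
Applying $e_b$ to \eqref{E:U} gives
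\[
\Pp_gU_b=2Q(U,U_b)+\sigma^aC_{ab}{}^cU_c+O(\bU^3).
\]
The terms $Q(U,U)$ and $Q(U,U_b)$ have the required form by Lemma \ref{L:Null} and polarization. Modulo products with a good factor, \eqref{E:Pi} and Corollary \ref{C:Good}(3) give
\[
\Pi\sigma^aC_{ab}{}^cU_c\equiv\ell^aC_{ab}{}^c\,\Pi U_c\equiv\ell^aC_{ab}{}^0\,\ell^c\Pi U_c\equiv\ell^aC_{ab}{}^0\,\Pi\sigma^cU_c .
\]
The last expression is $O(\bU^3)$ by \eqref{E:U}.
\end{proof}

\section{The Initial Value Problem and the Adapted Coordinates}\label{S:IVP}

\subsection{The local solution}
On $\Sigma$ we prescribe unit lapse and zero shift, and we choose $\partial_0g_{0\mu}$ so that $\Box_gy^\mu=0$ there. For small $|g-m|+|\Far|$, the reduced Einstein equations and the electromagnetic evolution equations form a quasilinear symmetric hyperbolic system for $(g,\partial g,\Far)$, with speeds at most $11/10$. The constraints and the wave coordinate condition propagate, so its solutions solve \eqref{E:System}; see \cite[Sections 4, 9 and 14]{Sp}.

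We use the standard local theory of such systems \cite{Ka,Ma}. Solutions are unique in domains of dependence. The time of existence is bounded below in terms of the $H^3$ norm of the data, and higher regularity persists on that interval. On a fixed bounded time interval, small $H^k$ data $(k\ge3)$ give a solution whose $H^k$ norm is bounded by a constant times that of the data.

As data for $\kappa_0,\kappa_1$ we take a dyad of the Gram-Schmidt frame of the $\partial/\partial y^\mu$. Let
\[
\Out=\{|y^0-1|<10^3+\tfrac34|\vec y|\}.
\]

\begin{lemma}\label{L:Local}\textbf{(The solution in $\Out$)}
The solution, the function $\rho$ and the frame exist and are smooth in $\Out$. In wave coordinates,
\[
|\partial^I(g-m)|+|\partial^IY|\lesssim\ep(\tau)\tau^{-|I|}\quad(|I|\le7),\qquad
|\partial^IU|\lesssim\ep(\tau)\tau^{-1-|I|}\quad(|I|\le6).
\]
\end{lemma}

\begin{proof}
Fix a point of $\Out$ at which $\tau=\lambda$. The solid cone of speed $11/10$ that joins it to $\Sigma$ has its base in $\{1+|\vec y|\approx\lambda\}$. Replace $y$ by $y/\lambda$ and $\Far,U$ by $\lambda\Far,\lambda U$. The Lagrangian becomes $\lambda^2\Lag(\lambda^{-2}\,\cdot)$, which satisfies \eqref{E:Lagrangian} uniformly in $\lambda\ge1$. We obtain a problem on a bounded region with data of size $O(\ep(\lambda))$. Hence $(g-m,\partial g,\Far)=O(\ep(\lambda))$ in $H^8$ on each slice, time derivatives included.

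In the Gram-Schmidt frame, \eqref{E:Weyl} is a linear symmetric hyperbolic system with $H^8$ coefficients. So the components of $\kappa_C$ differ from their constant initial values by $O(\ep(\lambda))$ in $H^8$. Thus $\rho$ and the frame are defined, and $Y=O(\ep(\lambda))$ in $H^8$.

On $\Sigma$, $U$ is a smooth function of $(g,\partial g,\Far)$. The energy estimate for \eqref{E:U} therefore gives $U=O(\ep(\lambda))$ in $H^8$. Since $\partial Y$ is determined algebraically by $U,Y,g,\partial g$, it satisfies the same bound. Now use $H^8\subset C^6$ and undo the scaling. The local solutions agree on overlaps by uniqueness.
\end{proof}

\subsection{The adapted coordinates}\label{SS:Coordinates}
We define a map $y=\Psi(t,x)$ on
\[
\Dom_{T_*}=\{1\le t\le T_*,\ r\le3t\}.
\]

Let $\Cone$ be the hypersurface ruled by the outgoing null geodesics normal to the sphere $\{|\vec y|=1\}\subset\Sigma$. Normalize their tangents as $e_0+n^je_j$, with $n\in S^2$. Let $t$ be the corresponding parameter, equal to $1$ on $\Sigma$. As long as $n$ maps each section $\{t=\mathrm{const}\}$ diffeomorphically onto $S^2$, we define $\Psi(t,t\omega)$ to be the point of that section at which $n=\omega$. Consequently,
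\begin{equation}\label{E:GaugeCone}
\Cone=\{q=0\}\ \text{is null with generator}\ \ell,\qquad \ell(t)=1\ \text{on}\ \Cone .
\end{equation}

Let $S=t\partial_t+r\partial_r$ and $\nu=1/20$. Fix a smooth function $0\le\zeta\le1$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$, and put
\[
V=V^a\partial_a=\zeta(r/t)S-\nu r\partial_r .
\]
We extend $\Psi$ off the cone by the ordinary differential equation $\Psi_*V=V^ae_a$.

To supply initial values for every orbit of $V$, we round off the tip of the cone. Let $\mathcal H=\{t=b(r)\}$, where $b$ is smooth, even, convex and positive, $b'(r)>0$ for $r>0$, and $b(r)=r$ for $r\ge\frac12$. On $\mathcal H$ we have $V(t-b)=\zeta(b-rb')+\nu rb'>0$. Each point of $\Dom_{T_*}$ is joined by an orbit of $V$ to a unique point of $\mathcal H$, at which $t$ is no larger. On $\mathcal H$ we let $\Psi$ be the identity for $t\le\frac12$ and the parametrization of $\Cone$ for $t\ge1$. In between we interpolate the two with a fixed cutoff.

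For trivial data, $\Psi$ is the identity. By Lemma \ref{L:Local}, all the ordinary differential equations just used have coefficients that are $O(\ep(1))$-close in $C^6$ to the trivial ones when $t\le64$. Hence
\begin{equation}\label{E:Layer}
\|\Psi-\mathrm{id}\|_{C^6(\Dom_{64})}\lesssim\ep(1).
\end{equation}

From now on all fields are pulled back by $\Psi$, and $\omega=x/r$. Define $\alpha^a=\theta^a-dx^a$. By construction,
\begin{equation}\label{E:GaugeV}
\alpha^a(V)=0,\qquad \Lie_V\alpha^a=\iota_Vd\theta^a,\qquad\text{and}\qquad \partial_r=\omega^je_j\ \text{ for }r\ge t/2 .
\end{equation}

\section{Norms and Differential Operators}\label{S:Norms}

For $T\ge64$ we cover the slab $\Dom(T)=\{T/2\le t\le T,\ r\le3t\}$ by \emph{cells}.
\begin{itemize}
\item For $R\in\{1,2,4,\dots\}$ with $R\le T/8$, the \emph{wave cell} $R$ is the part of the slab where $R/2\le|q|\le2R$. For $R=1$ it is the part where $|q|\le2$. Its coordinates are $(t/T,q/R,\omega)$.
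\item The \emph{outer cell}, which we label $R=T$, is the part where $|q|\ge T/16$. Its coordinates are $(t/T,x/T)$.
\end{itemize}
The wave cells cover $\{|q|\le T/8\}$, and cell $R$ has volume $\approx T^3R$. Let $H^k_R$ be the Sobolev space of cell $R$ in its own coordinates, and set
\[
\|f\|_{X^k_p}=\big\|(R/T)^{1/p}\|f\|_{H^k_R}\big\|_{\ell^p_R},\qquad p=1,2,\infty .
\]
These norms increase with $p$, up to constants. In four dimensions $H^5$ is an algebra that embeds in $C^2$. Hence
\begin{equation}\label{E:Holder}
\|ff'\|_{X^5_p}\lesssim\|f\|_{X^5_{p_1}}\|f'\|_{X^5_{p_2}}\quad\Big(\frac1p=\frac1{p_1}+\frac1{p_2}\Big),\qquad
\|f\|_{X^k_\infty}\le T^{1/2}\|f\|_{X^k_2}.
\end{equation}

Let $\sx_\pm=t\pm x_j\sigma^j$. Solutions and sources are measured by
\[
\|W\|_{G^k}=T\|W\|_{X_2^k}+\|\sx_-W\|_{X^k_\infty},\qquad
\|J\|_{S^k}=T^2\|J\|_{X_1^k}+T\|\sx_+J\|_{X^k_2}.
\]
We have $\sx_-=(t+r)\Pi^\perp-q\Pi$ and $\sx_+=(t+r)\Pi-q\Pi^\perp$. So we obtain equivalent norms if, in the second terms, we drop the outer cell and replace $\sx_-$ by $T\Pi^\perp$ and $\sx_+$ by $T\Pi$. Writing $\langle W,J\rangle=\langle\Pi W,\Pi J\rangle+\langle\Pi^\perp W,\Pi^\perp J\rangle$, we find
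\begin{equation}\label{E:Pairing}
\int_{\Dom(T)}|\langle W,J\rangle|\,dx\,dt\lesssim T\|W\|_{G^0}\|J\|_{S^0}.
\end{equation}

Let $Z$ range over the vectorfields in the following table, which also defines $\hat Z$ and $\check Z$.
\[
\begin{array}{c|cccc}
Z&\partial_\mu&S&\Omega_{jk}=x_j\partial_k-x_k\partial_j\ (j<k)&t\partial_j+x_j\partial_t\\ \hline
\hat Z-Z&0&0&\frac12\sigma^j\sigma^k&-\frac12\sigma^j\\
\check Z-Z&0&1&\frac12\sigma^j\sigma^k&\frac12\sigma^j
\end{array}
\]
In the coordinates of each cell, the $Z$ have uniformly smooth coefficients and uniformly span the tangent space. In particular,
\begin{equation}\label{E:Sobolev}
\sum_{|I|\le2}|Z^IW|\lesssim\frac{\|W\|_{G^5}}{(t\jq)^{1/2}},\qquad
\sum_{|I|\le2}|Z^I(\Pi^\perp W)|\lesssim\frac{\|W\|_{G^5}}{t}\quad\text{if }|q|\le t/8 .
\end{equation}

\begin{lemma}\label{L:Commute}\textbf{(Commutation)}
Let $\Pp=\sigma^\mu\partial_\mu$. Then $\Pp\hat Z=\check Z\Pp$, and
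\[
\|W\|_{G^5}\approx\sum_{|I|\le5}\|\hat Z^IW\|_{G^0},\qquad \sum_{|I|\le5}\|\check Z^IJ\|_{S^0}\lesssim\|J\|_{S^5}.
\]
\end{lemma}

\begin{proof}
The first identity is a direct computation with the anticommutation relations. The same relations show that $\check Z\sx_--\sx_-\hat Z$ and $\hat Z\sx_+-\sx_+\check Z$ vanish for rotations and boosts. They are constant matrices for translations, and they equal $2\sx_-$ and $0$ for $S$. The estimates follow by induction on $|I|$. The constant matrices are handled by $\|W\|_{X^k_\infty}\le T\|W\|_{X^k_2}$ and $\|J\|_{X^k_2}\le T\|J\|_{X^k_1}$.
\end{proof}

\section{The Bootstrap Assumption and the Energy Estimates}\label{S:Energy}

Let $H^5(\Cone_T)$ be the Sobolev space of $\Dom(T)\cap\{q=0\}$ in the coordinates $(t/T,\omega)$. Measuring one-forms by their Cartesian components, define
\begin{align*}
\mathcal E_\alpha(T)&=\|\alpha\|_{H^5(\Cone_T)}+\|\alpha\|_{X^5_\infty}+\sup_{R\le T/8}\frac TR\|\ell_a\alpha^a\|_{H^5_R},\\
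\mathcal E(T)&=\|\bU\|_{G^5}+\mathcal E_\alpha(T)+T^{-1}\|Y\|_{G^5}+\sup_{\Dom(T)}|Y| .
\end{align*}
Let $A$ be a large constant. We call $T_*\ge64$ \emph{admissible} if the following hold. The solution and the frame extend smoothly to a neighborhood of $\Out\cup\Psi(\Dom_{T_*})$. The construction of Section \ref{SS:Coordinates} defines a smooth immersion $\Psi$ on $\Dom_{T_*}$. Finally,
\begin{equation}\label{E:Bootstrap}
\mathcal E(T)\le A\ep(T)\qquad\text{for }64\le T\le T_* .
\end{equation}

Through Section \ref{S:Pointwise} we assume that $T_*$ is admissible and that $A^2\ep_0$ is sufficiently small. \emph{All implied constants are independent of $A$ and $T_*$.}

By \eqref{E:Bootstrap}, $|d\Psi-\mathrm{Id}|\lesssim A\ep_0$. Since $\Dom_{T_*}$ is convex, $\Psi$ is a bi-Lipschitz embedding with $|\Psi-\mathrm{id}|\lesssim A\ep_0t$. In particular, it maps $\{r\ge3t/2\}$ into $\Out$.

Consider the two cases
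\begin{equation}\label{E:Cases}
(W,\Pp',\mathfrak e(T))=(\bU,\Pp_g,\ep(T))\qquad\text{and}\qquad (W,\Pp',\mathfrak e(T))=(Y,\sigma^ae_a,T\ep(T)).
\end{equation}
In both of them,
\begin{equation}\label{E:Inflow}
\|W\|_{C^5(\Dom_{64})}\lesssim\ep(1),\qquad \|W\|_{H^5_T(\{2t\le r\le3t\})}\lesssim\mathfrak e(T)/T .
\end{equation}
The first bound follows from Lemma \ref{L:Local} and \eqref{E:Layer}. For the second, Lemma \ref{L:Local} bounds up to five derivatives $Te_a$ of $W$ pointwise. We convert them to coordinate derivatives one at a time, using $\partial_\mu=\theta^a_\mu e_a$ and $\|\theta\|_{H^5_T}\lesssim1$.

\begin{lemma}\label{L:Energy}\textbf{(Linear energy estimate)}
In both cases \eqref{E:Cases}, with suprema over $64\le T\le T_*$,
\[
\sup_T\frac{\|W\|_{G^5}}{\mathfrak e(T)}\lesssim1+\sup_T\frac{\|\Pp'W\|_{S^5}}{\mathfrak e(T)} .
\]
\end{lemma}

\begin{proof}
Denote the two suprema by $M_W$ and $M_J$. Write $\Pp'=\Pp+\mathcal K^\mu\partial_\mu$, where the $\mathcal K^\mu$ are symmetric. Since $dq=\ell_a\,dx^a$,
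\begin{equation}\label{E:eq}
e_a(q)=\ell_a-\ell_b\alpha^b(e_a).
\end{equation}
By \eqref{E:Holder} we also have $\|\mathcal B^a\|_{X^5_\infty}\lesssim A^2\ep_0^2/T$. Thus, in the coordinates $\mathsf z^i$ of any cell, \eqref{E:Bootstrap} gives
\begin{equation}\label{E:Perturbation}
\mathcal K^\mu\partial_\mu=T^{-1}\mathsf K^i\,\partial/\partial\mathsf z^i,\qquad\|\mathsf K\|_{H^5_R}\lesssim A\ep_0 .
\end{equation}
In particular, $|\partial_\mu\mathcal K^\mu|+\jq^{-1}|\mathcal K^\mu\partial_\mu q|\lesssim A\ep_0/t$.

Let $W_I=\hat Z^IW$ with $|I|\le5$. By Lemma \ref{L:Commute}, only \eqref{E:Perturbation} contributes to $\Pp'W_I-\check Z^I\Pp'W$. The terms of order six in $W$ cancel, because $\hat Z$ and $\check Z$ have the same scalar principal part. What remains is a sum of terms $T^{-1}\partial^i_{\mathsf z}\mathsf K\,\partial^{i'}_{\mathsf z}W$ with bounded coefficients, where $i,i'\le5$ and $i+i'\le6$. By the Sobolev inequalities, each is $\lesssim A\ep_0T^{-1}\|W\|_{H^5_R}$ in $H^0_R$. Hence
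\begin{equation}\label{E:Commuted}
\|\Pp'W_I\|_{S^0}\lesssim(M_J+A\ep_0M_W)\,\mathfrak e(T).
\end{equation}

Let $\zeta_1(r/t)$ be a cutoff equal to $1$ for $r\le2t$ and to $0$ for $r\ge3t$. For $R\ge1$ put $w=\zeta_1\cdot(2+\arctan(q/R))$. Since $\sigma^\mu\partial_\mu q=-2\Pi^\perp$,
\begin{multline*}
\partial_\mu\big(w\langle W_I,(\sigma^\mu+\mathcal K^\mu)W_I\rangle\big)+\frac{2\zeta_1R}{R^2+q^2}|\Pi^\perp W_I|^2\\
\le C|\langle W_I,\Pp'W_I\rangle|+\frac Ct\big(A\ep_0+\mathbf 1_{\{2t\le r\le3t\}}\big)|W_I|^2 ,
\end{multline*}
uniformly in $R$. Integrate over $64\le t\le t'$, where $t'\le T$, and cover this range by the slabs $\Dom(T')$ with $T'=2^{-j}T\ge64$. By \eqref{E:Pairing}, \eqref{E:Inflow} and \eqref{E:Commuted},
\[
\int_{\{t=t'\}}\zeta_1|W_I|^2+\frac1R\int_{\{64\le t\le t',\,|q|\le2R\}}\zeta_1|\Pi^\perp W_I|^2
\lesssim(1+M_WM_J+A\ep_0M_W^2)\sum_{T'}T'\mathfrak e(T')^2 .
\]
Because $\delta<\frac12$, the last sum is $\lesssim T\mathfrak e(T)^2$.

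Average the first term over $t'\in[T/2,T]$. In the second, take $t'=T$ and the supremum over the wave cells $R$. Together with \eqref{E:Inflow}, this bounds $T\|W_I\|_{G^0}^2$. Lemma \ref{L:Commute} now gives $M_W^2\lesssim1+M_WM_J+A\ep_0M_W^2$, which proves the claim.
\end{proof}

\begin{proposition}\label{P:Energy}\textbf{(Improved energy estimates)}
We have $\|\bU\|_{G^5}+T^{-1}\|Y\|_{G^5}\lesssim\ep(T)$.
\end{proposition}

\begin{proof}
We use Proposition \ref{P:Extended} and \eqref{E:Holder}. Any quadratic term is $\lesssim T^{-2}\|\bU\|_{G^5}^2$ in $X_1^5$. A quadratic term with a factor $\Pi^\perp\bU$ obeys the same bound in $X^5_2$ on the wave cells. A term $O(\bU^3)$ is bounded in $X_2^5$ by $\|\bU\|^2_{X^5_\infty}\|\bU\|_{X^5_2}\lesssim T^{-2}\|\bU\|^3_{G^5}$. Hence
\[
\|\Pp_g\bU\|_{S^5}\lesssim A^2\ep(T)^2\lesssim\ep(T),
\]
and Lemma \ref{L:Energy} bounds $\bU$.

By Lemma \ref{L:Null}, the coefficients of $\Pi Q'(U,\cdot)$ are good. Therefore
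\[
\|\sigma^ae_aY\|_{S^5}\lesssim\|U\|_{G^5}\,(T+\|Y\|_{G^5})\lesssim T\ep(T),
\]
and Lemma \ref{L:Energy} bounds $Y$.
\end{proof}

\section{Estimates for the Adapted Coordinates}\label{S:Coordinates}

\begin{proposition}\label{P:Cone}\textbf{(The geometry of the cone)}
We have $\|\alpha\|_{H^5(\Cone_T)}\lesssim\ep(T)$.
\end{proposition}

\begin{proof}
Write $f=O_\Cone(\ep)$ if $\|f\|_{H^5(\Cone_T)}\lesssim\ep(T)$ for all $T$. Any smooth expression that is at least quadratic in quantities of size $A\ep(T)$ in $H^5(\Cone_T)$ is $O_\Cone(\ep)$.

\emph{Step 1: traces.} By \eqref{E:GaugeV}, $\partial_rU=\omega^jU_j$, and $\partial_r$ commutes with $\Pi^\perp$. Apply the one-dimensional trace inequality in $q$ on the cell $R=1$. Proposition \ref{P:Energy} gives, with no loss of derivatives,
\begin{equation}\label{E:Traces}
t\,\Pi^\perp U=O_\Cone(\ep),\qquad t^{1/2}U=O_\Cone(\ep).
\end{equation}
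So $t$ times any good quantity is $O_\Cone(\ep)$. Moreover, $\mathrm{Ric}(\ell,\ell)=c|\phi_{AB}\xi^A\xi^B|^2+O(U^4)$, where $\ell=\xi\bar\xi$. Hence $t^2\mathrm{Ric}(\ell,\ell)=O_\Cone(\ep)$.

\emph{Step 2: the unknowns.} By \eqref{E:GaugeCone}, $\ell$ and the $\tilde e_j$ are tangent to $\Cone$. Define tensors on the unit sphere by
\[
\beta^k=t\,\ell(\omega^k),\qquad z_j=\tilde e_j(t),\qquad u_{jk}=t\,\tilde e_j(\omega_k)-(\delta_{jk}-\omega_j\omega_k).
\]
With $s=\log t$, we have $t\ell=\partial_s+\beta\cdot\nabla_{S^2}$. Since $\omega^je_j=\partial_r$, the quantities $(\beta,z,u)$ and $\alpha|_\Cone$ are smooth functions of each other and of $\omega$, and they vanish together. It suffices to show that $\beta,z,u=O_\Cone(\ep)$.

The generators are geodesics, so $\D_\ell\ell=t^{-1}\beta^ke_k+\Gamma(\ell)\ell$ equals $\varkappa\ell$ for some function $\varkappa$. The $e_0$ component gives $\varkappa=\theta^0(\Gamma(\ell)\ell)$. By Corollary \ref{C:Good}, $\varkappa$ and $\beta/t$ are good. Thus $t\varkappa,\beta=O_\Cone(\ep)$.

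\emph{Step 3: a transport estimate.} Suppose that $\|f\|_{H^5(\Cone_T)}\lesssim A\ep(T)$ and that $f=O(\ep(1))$ in $C^5$ for $t\le64$. We claim that
\begin{equation}\label{E:Transport}
(t\ell+1)f=O_\Cone(\ep)\quad\Longrightarrow\quad f=O_\Cone(\ep).
\end{equation}
Let $f_I$ be a derivative of $f$ of order at most five along $\partial_s$ and the rotations. The commutator with $t\ell$ is bounded in $L^2$ by $C\|\beta\|_{H^5}\|f\|_{H^5}$. So $(t\ell+1)f_I$ is $O(\ep(T))$ in $L^2(\Cone_T)$. Since $\dv\beta$ is small,
\[
\frac{d}{ds}\|f_I\|_{L^2(S^2)}+\frac34\|f_I\|_{L^2(S^2)}\le\|(t\ell+1)f_I\|_{L^2(S^2)} .
\]
Integrating and using $\delta<\frac34$ proves \eqref{E:Transport}.

\emph{Step 4: the estimate for $z$.} Since $\ell(t)=1$, we have $\ell(z_j)=[\ell,\tilde e_j](t)$, and
\[
[\ell,\tilde e_j]=\big\{C(\ell,\tilde e_j)-\ell(\omega_j\omega^k)e_k\big\}-\tilde e_j(\omega^k)\,\tilde e_k .
\]
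The vector in braces is tangent to $\Cone$ and has good frame components. On tangent vectors, $dt=\theta^0+z_k\theta^k$. Therefore $(t\ell+1)z_j=-u_{jk}z_k+O_\Cone(\ep)=O_\Cone(\ep)$. By \eqref{E:Transport}, $z=O_\Cone(\ep)$.

\emph{Step 5: the trace and the antisymmetric part of $u$.} The null second fundamental form of $\Cone$ is
\[
\chi_{jk}=g(\D_{\tilde e_j}\ell,\tilde e_k)=\tilde e_j(\omega_k)+g(\Gamma(\tilde e_j)\ell,\tilde e_k).
\]
By Corollary \ref{C:Good}, $\check\chi=t\chi-\mathrm{Id}$ equals $u+O_\Cone(\ep)$. Since $\chi$ is symmetric, the antisymmetric part of $u$ is $O_\Cone(\ep)$. The Raychaudhuri equation $\ell(\tr\chi)+|\chi|^2=\varkappa\tr\chi-\mathrm{Ric}(\ell,\ell)$ becomes
\[
(t\ell+1)\tr\check\chi=-|\check\chi|^2+t\varkappa(2+\tr\check\chi)-t^2\mathrm{Ric}(\ell,\ell)=O_\Cone(\ep).
\]
By \eqref{E:Transport}, $\tr u=O_\Cone(\ep)$.

\emph{Step 6: the rest of $u$.} Restrict the forms $\theta^a$ to a sphere $\{t=r=\mathrm{const}\}$. There $\omega_k\theta^k=\theta^0=-z_k\theta^k$. We may therefore write
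\[
\theta^k-\omega^k\theta^0=t\,(d\omega^k+P_{jk}\,d\omega^j)
\]
with a tensor $P$ on $S^2$. Inverting the relations of Step 2 shows that $P=-u$ up to quadratic terms in $(\beta,z,u)$.

Take the exterior derivative and project the index $k$ orthogonally to $\omega$. This gives the Codazzi equation
\[
\curl P=t^{-1}\big\{(\delta^k_j-\omega^k\omega_j)\,d\theta^j-d\omega^k\wedge\theta^0\big\},
\]
where $\curl$ is the covariant exterior derivative of the round sphere. Unit tangent vectors of $S^2$ correspond to vectors of size $\approx t$ that are orthogonal to $\ell$. So Corollary \ref{C:Good}(2) and Step 4 give $\curl P=O_\Cone(\ep)$.

Let $\hat P$ be the trace-free symmetric part of $P$. On such tensors, $\curl$ is the dual of the divergence, which is elliptic and injective on $S^2$. Hence, for $0\le i\le5$,
\[
\|\partial_s^i\hat P\|_{H^{5-i}(S^2)}\lesssim\|\partial_s^i\curl P\|_{H^{4-i}(S^2)}+\|\partial_s^i(P-\hat P)\|_{H^{5-i}(S^2)} .
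\]
Take the $L^2$ norm in $s$ and use Step 5. We obtain $P=O_\Cone(\ep)$, and so $u=O_\Cone(\ep)$.
\end{proof}

\begin{proposition}\label{P:Alpha}\textbf{(The coframe away from the cone)}
We have $\mathcal E_\alpha(T)\lesssim\ep(T)$.
\end{proposition}

\begin{proof}
\emph{The region $r\ge t/2$.} Integration in $q$ from the cone gives
\begin{equation}\label{E:Integrate}
\|f\|_{H^5_R}\lesssim\|f\|_{H^5(\Cone_T)}+\sum_{R'\le R}R'\|\partial_rf\|_{H^5_{R'}},
\end{equation}
where the outer cell is restricted to $r\ge t/2$. Let $X$ be $\partial_t$ or $T^{-1}\Omega_{jk}$. These fields commute with $\partial_r$, and together with $\partial_r$ they span the tangent space. By \eqref{E:GaugeV},
\[
\alpha^a(\partial_r)=0,\qquad \partial_r\big(\alpha^a(X)\big)=d\theta^a(\partial_r,X).
\]
The components of $d\theta^a$ are linear in $U$, with coefficients bounded in $X^5_\infty$. So they are $O(\ep(T)/T)$ in $X^5_1$. Now \eqref{E:Integrate} and Proposition \ref{P:Cone} give $\|\alpha\|_{H^5_R}\lesssim\ep(T)$.

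The one-form $\ell_a\alpha^a$ vanishes at points of $\Cone$, by \eqref{E:GaugeCone} and \eqref{E:GaugeV}. Also $\partial_r\ell_a=0$, and $\ell_a\,d\theta^a$ has good frame components by Corollary \ref{C:Good}(1). So $\partial_r(\ell_a\alpha^a(X))$ is $O(\ep(T)/T)$ in $H^5_{R'}$ on every wave cell. Then \eqref{E:Integrate} gives $\|\ell_a\alpha^a\|_{H^5_R}\lesssim\ep(T)R/T$.

\emph{The region $r\le t/2$.} For $t\le64$ we use \eqref{E:Layer}. For $t\ge64$ we use the variables $s=\log t$ and $v=x/t$, in which $V=\zeta(|v|)\partial_s-\nu\,v\cdot\partial_v$.

Let $\alpha'$ be $\alpha$ times a fixed cutoff that equals $1$ on $\{t\ge64,|v|\le\frac12\}$ and is supported in $\{t\ge32,|v|\le\frac23\}$. Put $f=\Lie_V\alpha'$. By \eqref{E:GaugeV}, Proposition \ref{P:Energy}, \eqref{E:Layer} and the first part of the proof, $\|f\|_{H^5_T}\lesssim\ep(T)$.

The flow of $-V$ is
\[
\Theta_\varsigma(s,v)=\Big(s-\int_0^\varsigma\zeta(\ex^{\nu\varsigma'}|v|)\,d\varsigma',\ \ex^{\nu\varsigma}v\Big).
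\]
Each orbit leaves the support of $\alpha'$, so $\alpha'=\int_0^\infty\Theta_\varsigma^*f\,d\varsigma$. The derivatives of $\Theta_\varsigma$ of order $i\ge1$ are $O(\ex^{i\nu\varsigma})$, and its Jacobian is at least $1$. While the orbit stays in $\{|v|\le\frac23\}$, the variable $s$ decreases by $\varsigma-O(1)$. The components of a one-form in the basis $ds,dv$ are comparable to $t$ times its Cartesian components. It follows that
\[
\|\Theta_\varsigma^*f\|_{H^5_T}\lesssim\ex^{-\varsigma}\,\ex^{6\nu\varsigma}\,\ex^{\delta\varsigma}\ep(T).
\]
This is integrable in $\varsigma$ because $6\nu+\delta<1$.
\end{proof}

In particular, by \eqref{E:eq},
\begin{equation}\label{E:FramePointwise}
|e_a-\partial_a|\lesssim\ep(t),\qquad|e_a(q)-\ell_a|\lesssim\ep(t)\jq/t .
\end{equation}
Also, \eqref{E:Perturbation} now holds with $\ep(T)$ in place of $A\ep_0$.

\section{Pointwise Decay Estimates}\label{S:Pointwise}

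Let $\mathcal W=\{64\le t\le T_*,\ |q|\le t/8\}$. Outside $\mathcal W$ we have $\jq\approx t$, and the estimates of Proposition \ref{P:Pointwise} below follow from \eqref{E:Sobolev}, \eqref{E:Inflow} and Proposition \ref{P:Energy}.

\begin{lemma}\label{L:ODE}\textbf{(Transport inequality)}
In $\mathcal W$, every array $W$ satisfies
\[
|\ell(r\Pi W)|\lesssim t|\Pi\sigma^ae_aW|+\ep(t)|W|+\sum_{|I|\le1}|Z^I(\Pi^\perp W)| .
\]
\end{lemma}

\begin{proof}
By \eqref{E:Pi} and $\omega^j\tilde e_j=0$,
\[
\Pi\sigma^ae_aW=\Pi\,\ell W+\Pi\sigma^j\Pi^\perp\tilde e_jW=\Pi\,\ell W+\Pi\sigma^j\tilde e_j(\Pi)W+\Pi\sigma^j\tilde e_j(\Pi^\perp W).
\]
From \eqref{E:FramePointwise} we have
\[
\sigma^j\tilde e_j(\Pi)=r^{-1}+O(\ep/t),\qquad \ell(\Pi)=O(\ep/t),\qquad \ell(r)=1+O(\ep),
\]
and $|\tilde e_jf|\lesssim t^{-1}\sum_Z|Zf|$. The claim follows.
\end{proof}

\begin{proposition}\label{P:Pointwise}\textbf{(Upgraded pointwise estimates)}
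On $\Dom_{T_*}$,
\[
|Y|\lesssim\ep(t),\qquad t\sum_{|I|\le1}|Z^IU|\le\exp\Big(C\int_{\jq}^{4t}\ep(\lambda)\frac{d\lambda}\lambda\Big)-1 .
\]
\end{proposition}

\begin{proof}
Follow the integral curve of $\ell$ backwards from a point of $\mathcal W$. Along it, $\ell(t)\approx1$. It reaches $\{t=64\}\cup\{|q|=t/8\}$ at some time $t_0$, and there $\jq\approx t_0$.

By Lemma \ref{L:Null}, \eqref{E:Sobolev} and $|Y|\le1$, we have $|\Pi\sigma^ae_aY|\lesssim\ep(t)/t$. Lemma \ref{L:ODE} and Proposition \ref{P:Energy} then give $|\ell(r\Pi Y)|\lesssim\ep(t)$. Hence
\[
r|\Pi Y|\lesssim t_0\ep(t_0)+\int_{t_0}^t\ep(\lambda)\,d\lambda\lesssim t\ep(t).
\]
The component $\Pi^\perp Y$ is bounded by \eqref{E:Sobolev}.

Next, for $|I|\le1$ we claim that
\[
|\Pi\sigma^ae_a\hat Z^IU|\lesssim\frac{\ep(t)}t\sum_{|I'|\le1}|Z^{I'}U| .
\]
The commutator with $\sigma^ae_a$ satisfies this bound by \eqref{E:Perturbation}. The cubic terms of \eqref{E:U}, including $\mathcal B^ae_aU$, satisfy it because $\sum_{|I'|\le1}|Z^{I'}\bU|^2\lesssim\ep(t)^2/t$. For the quadratic term, use the relation between $\hat Z\sx_+$ and $\sx_+\check Z$ from Lemma \ref{L:Commute}, and write $\sx_+Q=(t+r)\Pi Q-q\Pi^\perp Q$. The first summand has a good factor. For the second, $\jq\sum_{|I'|\le1}|Z^{I'}U|\lesssim\ep(t)$. This proves the claim.

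Let $f=\sum_{|I|\le1}r|\Pi\hat Z^IU|$. By Lemma \ref{L:ODE} and \eqref{E:Sobolev}, $|\ell f|\lesssim t^{-1}\ep(t)(1+f)$. Put $\mathcal J_0=\int_{t_0}^{4t}\ep\,d\lambda/\lambda$. At time $t_0$ we have $f\lesssim\ep(t_0)\lesssim\mathcal J_0$. So Gronwall's lemma gives $1+f\le\ex^{C\mathcal J_0}$.

It remains to compare $t_0$ with the final value of $\jq$. By \eqref{E:FramePointwise}, $|\ell(\log\jq)|\lesssim\ep(t)/t$, so $|\log(\jq/t_0)|\lesssim1+\mathcal J_0$. Therefore
\[
\mathcal J_0\lesssim\int_{\jq}^{4t}\ep\,\frac{d\lambda}\lambda+\ep_0\mathcal J_0 ,
\]
and the last term can be absorbed. The components $\Pi^\perp\hat Z^IU$ are $O(\ep(t)/t)$.
\end{proof}

\section{Global Existence and Stability}\label{S:Global}

\subsection{Statement and proof of the stability theorem}

\begin{theorem}\label{T:Main}\textbf{(Global stability without decay)}
Let $\Lag$ be smooth and satisfy \eqref{E:Lagrangian}, and let $0\le\delta<\frac12$. There are constants $\ep_0,C>0$ with the following property. Let $\ep:[1,\infty)\to(0,\ep_0]$ be nonincreasing, with $\lambda^\delta\ep(\lambda)$ nondecreasing; for example, $\ep$ may be constant. Let $(\bar g,K,\mathfrak D,\mathfrak B)$ be smooth data on $\R^3$ that satisfy the constraints and
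\[
\sN(\lambda)\le\ep(\lambda)\qquad\text{for all }\lambda\ge1 .
\]
Then \eqref{E:System} has a smooth solution $(g,\Far)$ with these data, in wave coordinates $y$, on all of $\R^{1+3}$. It is globally hyperbolic, and it is future and past causally geodesically complete.

Let $\tau=1+|y|$. Let $\mathsf d$ be $1$ plus the Euclidean distance from $y$ to the future and past outgoing null hypersurfaces of the unit sphere in $\Sigma$. Then
\begin{align}
|g-m|&\le C\ep(\tau),\label{E:MainMetric}\\
|\Far|+\mathsf d\,|\mathrm{Riem}(g)|&\le\frac1\tau\Big\{\exp\Big(C\int_{\mathsf d}^{4\tau}\ep(\lambda)\frac{d\lambda}{\lambda}\Big)-1\Big\}.\label{E:MainDecay}
\end{align}
\end{theorem}

\begin{remark}
For constant $\ep$, the right-hand side of \eqref{E:MainDecay} is $\tau^{-1}\{(4\tau/\mathsf d)^{C\ep}-1\}$. For $\ep(\lambda)=\ep(1)\lambda^{-\delta}$ with $\delta>0$, it is $O(\ep(1)\tau^{-1}\mathsf d^{-\delta})$. For any nontrivial data with $\sN\le\ep_0$ one may take
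\[
\ep(\lambda)=\sup_{\mu\ge1}\min\{1,(\mu/\lambda)^{1/4}\}\sN(\mu),
\]
which tends to zero if $\sN$ does.
\end{remark}

\begin{proof}
We treat $y^0\ge1$. The past follows by time reversal, which preserves \eqref{E:Lagrangian}.

\emph{Closing the bootstrap.} By Lemma \ref{L:Local} and \eqref{E:Layer}, $T_*=64$ is admissible when $A$ is large. For any admissible $T_*$, Propositions \ref{P:Energy}, \ref{P:Alpha} and \ref{P:Pointwise} give $\mathcal E(T)\le C_0\ep(T)$, with $C_0$ independent of $A$. The function $\mathcal E$ is continuous except at powers of $2$, where a cell is added and $\mathcal E$ changes by a bounded factor. We fix $A$ to be a large multiple of $C_0$, and then we choose $\ep_0$.

\emph{Continuation.} Fix $\bar T$ and let $T_*\le\bar T$ be admissible. By \eqref{E:Bootstrap}, near $t=T_*$ the map $\Psi$ is bounded in $H^6$, and the wave coordinate components of $g$ and $\Far$ are bounded in $H^5$. The bounds depend only on $\bar T$. Taking traces, $\Psi(\{t=T_*\})$ is a graph of small slope that is bounded in $H^5$. On it, $(g,\partial g,\Far)$ is bounded in $H^3$, and $|g-m|+|\Far|$ is small. Its part $r\ge2T_*$ lies well inside $\Out$.

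The local theory therefore extends the smooth solution to a neighborhood of this graph whose thickness depends only on $\bar T$. The extension agrees with the solution in $\Out$, by uniqueness. The $\kappa_C$ extend as well, since they solve a linear equation.

In this neighborhood we continue $\Psi$ by its defining differential equations. As long as \eqref{E:Bootstrap} holds, the construction cannot degenerate:
\begin{itemize}
\item $d\rho$ is bounded, so $\kappa_{0A}\kappa_1^A$ stays away from zero;
\item the Gauss map $n$ evolves by the flow of $\beta$, which is bounded in $C^1$, so it remains a diffeomorphism;
\item $d\Psi$ is close to the identity, so $\Psi$ remains an immersion, and it stays in the neighborhood for a time $\eta=\eta(\bar T)>0$.
\end{itemize}
Since \eqref{E:Bootstrap} improves itself, a continuity argument shows that $T_*+\eta$ is admissible. Hence every $T_*\ge64$ is admissible.

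\emph{The estimates.} The map $\Psi-\mathrm{id}$ has a small Lipschitz constant and is $O(\ep_0t)$. By the contraction principle, the image of $\Psi$ contains $\{y^0\ge10^3,\ |\vec y|\le\frac43y^0\}$. Together with $\Out$, this set covers $\{y^0\ge1\}$.

The inverse metric in wave coordinates is $m^{ab}(\delta^\mu_a+Y^\mu_a)(\delta^\nu_b+Y^\nu_b)$. So Lemma \ref{L:Local} and Proposition \ref{P:Pointwise} give \eqref{E:MainMetric}, which implies global hyperbolicity. On the image of $\Psi$ we have $\tau\approx t$, $\mathsf d\approx\jq$, and
\[
|\Far|+\jq|\mathrm{Riem}|\lesssim|U|+\jq\Big(\sum_a|e_aU|+|U|^2\Big)\lesssim\sum_{|I|\le1}|Z^IU| .
\]
Thus \eqref{E:MainDecay} follows from Proposition \ref{P:Pointwise}. In $\Out$ we have $\mathsf d\approx\tau$, and \eqref{E:MainDecay} follows from Lemma \ref{L:Local}.

\emph{Completeness.} By \eqref{E:MainMetric}, a future inextendible causal geodesic eventually stays in the image of $\Psi$, and $t\to\infty$ along it. Write its affine tangent as $p^0X$, where $X=e_0+v^je_j$ and $|v|\le1$. Then $X(t)\approx1$ and $X(\log p^0)=-\theta^0(\Gamma(X)X)$.

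Put $\vartheta=-g(X,\ell)=1-v\cdot\omega\ge0$. The part of $v$ orthogonal to $\omega$ has squared length at most $2\vartheta$. So \eqref{E:BadGamma} gives $|\theta^0(\Gamma(X)X)|\lesssim\vartheta|U|$ for $U\in\Nul_\omega$. For general $U$, the bound is therefore $\vartheta|U|+|\Pi^\perp U|$.

Let $\zeta_2\ge0$ be a cutoff equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac12,\frac12]$. By \eqref{E:Sobolev},
\[
|X(\log p^0)|\lesssim\frac{\ep_0}t+\ep_0\frac{\zeta_2(q/t)\,\vartheta}{(t\jq)^{1/2}} .
\]
The function $\mathcal G=t^{-1/2}\int_0^q\zeta_2(q'/t)\langle q'\rangle^{-1/2}dq'$ is bounded. By \eqref{E:FramePointwise}, $X(q)=-\vartheta+O(\ep_0\jq/t)$. Hence
\[
X(\mathcal G)=-\frac{\zeta_2(q/t)\,\vartheta}{(t\jq)^{1/2}}+O(1/t).
\]
It follows that $X(\log p^0+C\ep_0\mathcal G)\le C'\ep_0/t$, so $p^0=O(t^{C'\ep_0})$ along the geodesic. Its affine length is comparable to $\int^\infty dt/p^0$, which is infinite.
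\end{proof}

\subsection{Sharpness of the hypothesis}\label{SS:Sharp}

The first proposition uses the rescaling argument of Shen \cite{Sh3}, who states it for power weights.

\begin{proposition}\label{P:Sharp}\textbf{(No growing weight is admissible)}
Let $w\ge1$ satisfy $w(\lambda)\to\infty$, and let $\ep>0$. There are smooth vacuum data on $\R^3$ with $\sN\le\ep w$ whose maximal development is null geodesically incomplete.
\end{proposition}

\begin{proof}
Li and Yu \cite{LY} construct smooth complete vacuum data $(\bar g,K)$ on $\R^3$, equal to a Kerr slice outside a compact set, whose development contains a closed trapped surface. By Penrose's theorem \cite{Pe}, this development is null geodesically incomplete. After a compactly supported change of coordinates, $\bar g_{jk}(0)=\delta_{jk}$.

The data $(\bar g(x/\mu),\mu^{-1}K(x/\mu))$ have a homothetic development, and they satisfy $\sN(\lambda)\le C\min\{1,\lambda/\mu\}$. For large $\mu$, this is at most $\ep w(\lambda)$ for every $\lambda$.
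\end{proof}

\begin{proposition}\label{P:Examples}\textbf{(Non-decaying data exist)}
For all small $\ep>0$ there are smooth vacuum data $(\bar g,0)$ on $\R^3$ such that $\sN\lesssim\ep$ and
\[
\sup_{2^i\le|x|\le2^{i+1}}|x|^2|\mathrm{Ric}(\bar g)|\gtrsim\ep\qquad\text{for every integer }i\ge0 .
\]
\end{proposition}

\begin{proof}
The constraints reduce to the vanishing of the scalar curvature of $\bar g$. Its linearization at the Euclidean metric $\mathsf e$ is $\mathsf Lh=\partial_j\partial_kh_{jk}-\Delta\tr h$. Let $\mathsf C^n_a$ be the weighted $C^{n,1/2}$ H\"older space of fields that are $O(\langle x\rangle^{-a})$ and gain one power with each derivative.

We first construct a bounded right inverse $\mathsf R:\mathsf C^9_2\to\mathsf C^{11}_0$ of $\mathsf L$. Given $f$, let $f_0$ be its spherical mean times a radial cutoff that vanishes for $r\le1$ and equals $1$ for $r\ge2$. Define $u_0$ by $(r^2u_0)''=r^2f_0$, with $u_0=0$ near $r=0$, and set
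\[
u_1(x)=-\frac1{4\pi}\int\Big(\frac1{|x-x'|}-\frac1{|x'|}\Big)(f-f_0)(x')\,dx' .
\]
Split this integral at $|x'|=2|x|$. Since $f-f_0$ has zero spherical means for $r\ge2$, the function $u_1$ is bounded. By the Schauder estimates it belongs to $\mathsf C^{11}_0$, and so does $u_0$. Now $\Delta u_1=f-f_0$ and $\partial_j\partial_k(u_0\omega_j\omega_k)=f_0$. Hence we may take
\[
\mathsf Rf=u_0\,\omega\otimes\omega-\tfrac12(u_0+u_1)\,\mathsf e .
\]

Let $h_*\neq0$ be a smooth symmetric tensor supported in $\{1<r<2\}$ that is trace-free and divergence-free; a linearized Cotton-York tensor is an example. Put $h=\sum_{i\ge0}h_*(2^{-i}x)$, so that $\mathsf Lh=0$. By the contraction principle, there is $f=O(\ep^2)$ in $\mathsf C^9_2$ for which $\mathsf e+\ep h+\mathsf Rf$ is scalar-flat.

To obtain smoothness, approximate this metric by a smooth one, with errors $O(\ep^2\langle x\rangle^{-100})$ in derivatives of order at most $11$. Then restore scalar-flatness with a conformal factor $1+O(\ep^2)$, where the correction lies in $\mathsf C^{10}_{1/2}$. This is possible because the conformal Laplacian is a small perturbation of a multiple of the isomorphism $\Delta:\mathsf C^{10}_{1/2}\to\mathsf C^8_{5/2}$. The factor is smooth by elliptic regularity.

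The resulting metric satisfies $\sN\lesssim\ep$ and $\mathrm{Ric}(\bar g)=-\frac\ep2\Delta h+O(\ep^2\langle x\rangle^{-2})$. Since $\Delta h_*\not\equiv0$, the claim follows.
\end{proof}

\begin{thebibliography}{ERW}

\bibitem[Al]{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. \textbf{145} (2001), 597--618.

\bibitem[BZ]{BZ} L. Bieri and N. Zipser, \emph{Extensions of the stability theorem of the Minkowski space in general relativity}, American Mathematical Society, 2009.

\bibitem[ChK]{ChK} X. Chen and S. Klainerman, \emph{Forward construction of vacuum initial data with borderline decay}, arXiv:2606.08716.

\bibitem[CK]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem[ERW]{ERW} F. B. Estabrook, R. S. Robinson and H. D. Wahlquist, \emph{Hyperbolic equations for vacuum gravity using special orthonormal frames}, Classical Quantum Gravity \textbf{14} (1997); arXiv:gr-qc/9703072.

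\bibitem[Ka]{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Rational Mech. Anal. \textbf{58} (1975), 181--205.

\bibitem[Kl]{Kl} S. Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. \textbf{23}, American Mathematical Society, 1986, 293--326.

\bibitem[LY]{LY} J. Li and P. Yu, \emph{Construction of Cauchy data of vacuum Einstein field equations evolving to black holes}, Ann. of Math. \textbf{181} (2015), 699--768.

\bibitem[LR]{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. \textbf{171} (2010), 1401--1477.

\bibitem[Lo]{Lo} J. Loizelet, \emph{Solutions globales des \'equations d'Einstein-Maxwell}, Ann. Fac. Sci. Toulouse Math. \textbf{18} (2009), 565--610.

\bibitem[LOW]{LOW} J. Luk, S.-J. Oh and C. Warnick, \emph{Stability of the Minkowski spacetime in Newman-Unti gauge}, arXiv:2606.31090.

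\bibitem[LuR]{LuR} J. Luk and I. Rodnianski, \emph{Nonlinear interaction of impulsive gravitational waves for the vacuum Einstein equations}, Camb. J. Math. \textbf{5} (2017), 435--570.

\bibitem[Ma]{Ma} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.

\bibitem[MTT]{MTT} J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Price's law on nonstationary space-times}, Adv. Math. \textbf{230} (2012), 995--1028.

\bibitem[Ne]{Ne} J. M. Nester, \emph{Special orthonormal frames}, J. Math. Phys. \textbf{33} (1992), 910--913.

\bibitem[Pe]{Pe} R. Penrose, \emph{Gravitational collapse and space-time singularities}, Phys. Rev. Lett. \textbf{14} (1965), 57--59.

\bibitem[PR]{PR} R. Penrose and W. Rindler, \emph{Spinors and space-time}, Vol. 1, Cambridge University Press, 1984.

\bibitem[Sh1]{Sh1} D. Shen, \emph{Global stability of Minkowski spacetime with minimal decay}, arXiv:2310.07483.

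\bibitem[Sh2]{Sh2} D. Shen, \emph{Exterior stability of Minkowski spacetime with borderline decay}, arXiv:2405.00735.

\bibitem[Sh3]{Sh3} D. Shen, \emph{Global stability of Minkowski spacetime with borderline decay}, arXiv:2611.36865.

\bibitem[SW]{SW} D. Shen and J. Wan, \emph{Sharp decay and regularity thresholds for Minkowski stability in spherical symmetry}, arXiv:2611.34283.

\bibitem[Sp]{Sp} J. Speck, \emph{The global stability of the Minkowski spacetime solution to the Einstein-nonlinear electromagnetic system in wave coordinates}, arXiv:1009.6038; Anal. PDE \textbf{7} (2014), 771--901.

\bibitem[Wi]{Wi} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\end{thebibliography}
\end{document}
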